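\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\F}{\mathfrak F}
\newcommand{\Sh}{\mathcal S}
\newcommand{\G}{\mathbf G}
\newcommand{\U}{\mathcal U}
\newcommand{\ii}{\mathrm i}
\newcommand{\bi}{\mathbf i}
\newcommand{\T}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\qKZ}{\operatorname{qKZ}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Real}{\operatorname{Re}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{remark}{Remark}

\begin{document}

\title{The hypergeometric map for simple Lie algebras}
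\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the rational quantized Knizhnik--Zamolodchikov equation of an arbitrary simple Lie algebra by Mellin--Barnes integrals. Away from roots of unity, we prove that the integrals give all solutions, compute their determinant, and find all their singularities.
\end{abstract}

\maketitle

\section{Introduction}

The quantized Knizhnik--Zamolodchikov (qKZ) equation is the difference analogue of the KZ equation of conformal field theory. It governs form factors \cite{S} and matrix elements of vertex operators \cite{FR}. Its rational version is written in terms of the $R$ matrices of the Yangian $Y_\hbar(\g)$ of a simple Lie algebra $\g$.

Schechtman and Varchenko \cite{SV} solved the KZ equation by hypergeometric integrals for all $\g$ at once. For the qKZ equation the corresponding theory was developed for $sl(2)$. After the Jackson integrals of \cite{M}, \cite{R}, Tarasov and Varchenko \cite{TV2} found a basis of solutions given by Mellin--Barnes integrals, computed its determinant, and labelled the solutions by vectors of a module over the quantum affine algebra. Mukhin and Varchenko \cite{MV} showed that the resulting \emph{hypergeometric map} respects submodules, and located its poles and kernels. In higher rank there are integral formulas for $gl(N)$ \cite{TV1}, \cite{MTT}, \cite{TV4}, for the vector representation of $so(N)$ \cite{BFK}, and, by way of Nakajima varieties, for fundamental modules in simply laced types \cite{AO}. To our knowledge, no formula was available for general modules outside type $A$.

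In this paper we construct the hypergeometric map for every simple $\g$ and for tensor products $V(z)=V_1(z_1)\T\dots\T V_n(z_n)$ of finite-dimensional irreducible Yangian modules. We scale the step of the qKZ equation to $-1$ and set $q=e^{\pi\ii\hbar}$. To each word $\theta=X_{i_1,k_1}\cdots X_{i_l,k_l}$ in the lowering generators of the quantum loop algebra $U_q(L\g)$ we attach an integral
\[
I(\theta)=\frac1{(2\pi\ii\hbar)^l}\int\Phi_\theta(t,z,\mu)\,w(t,z)\,dt_1\cdots dt_l .
\]
Here $\mu\in\h$ is the twist parameter of the equation, $\Phi_\theta$ is an explicit product of gamma functions and exponentials, and $w$ is a rational function with values in $V(z)$, given by a finite recursion over the positive roots. Each letter of $\theta$ contributes one contour, which encloses the contours of the letters to its right. We prove the following.

\smallskip
1. For every $\hbar\ne0$ the integrals solve the qKZ equation. As functions of $\mu$ they are flat sections of the trigonometric Casimir connection, see Theorem \ref{solutions}.

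\smallskip
2. Let $\hbar\notin\Q$. For generic $z$, the integral $I(\theta)$ depends only on the vector $\theta v$ in the corresponding tensor product $V_q(z)$ of $U_q(L\g)$ modules, where $v$ is the highest vector. This defines an isomorphism
\[
\qKZ(z):\;V_q(z)\to V(z).
\]
In particular, all solutions are hypergeometric, see Theorem \ref{map}.

\smallskip
3. The map $\qKZ(z)$ is holomorphic and invertible exactly off the hyperplanes $z_j-z_k=c-m$, where $j<k$, $m\in\Z_{>0}$, and $c$ is a pole of the $R$ matrix of $V_j\T V_k$ or of its inverse. Near every point, including multiple intersections of these hyperplanes, it is a trigonometric $R$ matrix followed by a holomorphic isomorphism, see Theorem \ref{singularities}. Its determinant is an elementary factor times a product of gamma functions, see Theorem \ref{determinant}.

\smallskip
4. At points where $V(z)$ is reducible and a nonresonance condition holds, the map and its residues carry submodules to submodules. On irreducible subquotients they induce the hypergeometric maps of those subquotients, see Theorem \ref{functorial}.

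\smallskip
The proofs are uniform in $\g$. They rest on two published constructions: the triangular factor of the universal $R$ matrix of the Yangian, due to Gautam, Toledano Laredo and Wendlandt \cite{GTW}, and the functor from Yangian modules to $U_q(L\g)$ modules of Gautam and Toledano Laredo \cite{GT1}. That functor was related to an abelian version of the qKZ equation in \cite{GT2}.

Several other ideas are borrowed. The passage from a product formula for weight functions to the qKZ equation goes back to \cite{R}, \cite{TV1}. Weight functions for all quantum affine algebras were constructed in \cite{EKP}, and they appear as matrix elements of $R$ matrices in \cite{AO}. Nested contours are used for the KZ equation in \cite{FW} and for pairings of shuffle algebras in \cite{E}, \cite{NT}. Here they keep the integration variables far apart, so that the poles of the integrand cannot pinch the contour.

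The paper is organized as follows. In Section \ref{rational section} we construct the weight function. In Section \ref{quantum section} we collect the facts we need about the quantum loop algebra. In Sections \ref{equation section}--\ref{map section} we define the integrals and the hypergeometric map. Sections \ref{asymptotic section}--\ref{submodule section} treat its asymptotics, singularities, determinant and functorial properties.

\section{Rational hypergeometric space and weight functions}\label{rational section}

\subsection{The Yangian}\label{yangian section}

Let $\g$ be a complex simple Lie algebra with Cartan subalgebra $\h$ and simple roots $\al_i$. Normalize the invariant form so that short roots have square $2$. For $\al>0$ choose root vectors $e_\al,f_\al$ with $(e_\al,f_\al)=1$, and write $e_i,f_i$ when $\al=\al_i$. Define $\rho^\vee\in\h$ by $\al_i(\rho^\vee)=1$. Fix $\hbar\ne0$ and set
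\[
\hbar_{ij}=\hbar\,(\al_i,\al_j)/2,\qquad \Lambda=\tfrac\hbar2\,\Z .
\]

We use the conventions of \cite{GTW}. The Yangian $Y=Y_\hbar(\g)$ is generated by the coefficients of the currents
\[
\xi_i(u)=1+\hbar\sum_{r\ge0}\xi_{i,r}u^{-r-1},\qquad x^\pm_i(u)=\hbar\sum_{r\ge0}x^\pm_{i,r}u^{-r-1}.
\]
It contains $U\g$ as a Hopf subalgebra, with $x^+_{i,0}=e_i$, $x^-_{i,0}=f_i$, $\xi_{i,0}=[e_i,f_i]$. Let $Y^\pm$ be the subalgebras generated by the $x^\pm_{i,r}$. Define a linear map $T:\h\to Y$ by $T(\xi_{i,0})=\xi_{i,1}-\hbar\xi_{i,0}^2/2$. Then
\begin{gather}
[T(h),x^\pm_{i,r}]=\pm\al_i(h)\,x^\pm_{i,r+1},\label{Tx}\\
\Delta T(h)=T(h)\T1+1\T T(h)-\hbar\sum_{\al>0}\al(h)\,f_\al\T e_\al .\label{DT}
\end{gather}

All modules in this paper are finite-dimensional. The currents act on them by rational functions of $u$. The module $V(z)$, $z\in\C$, is obtained from $V$ by replacing $u$ with $u-z$. This replaces $T(h)$ with $T(h)+zh$. A nonzero vector $v$ is a \emph{highest vector} if
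\[
x_i^+(u)v=0,\qquad \xi_i(u)v=\psi_i(u)v,\qquad \psi_i(u)=P_i(u+\hbar_{ii})/P_i(u),
\]
where the $P_i$ are monic polynomials, called Drinfeld polynomials. We denote the weight of $v$ by $\la$ and write $T(h)v=\tau(h)v$. A tensor product of highest vectors is a highest vector, and Drinfeld polynomials multiply. An irreducible module is determined by the Drinfeld polynomials of its highest vector \cite{CP}.

Fix irreducible modules $V_1,\dots,V_n$ whose Drinfeld polynomials have all their roots in $\Lambda$. Let $v_j\in V_j$ be highest vectors, of weights $\la_j$. For $z\in\C^n$ set
\[
V(z)=V_1(z_1)\T\dots\T V_n(z_n),\qquad v=v_1\T\dots\T v_n,\qquad \Xi=\bigcup_j\,(z_j+\Lambda).
\]
The module $V(z)$ is irreducible if $z_j-z_k\notin\Lambda$ for all $j\ne k$, see \cite{GW}. It follows that every tensor product of irreducible modules has the form $V(z)$ for suitable data.

Let $R_{jk}(x)\in\operatorname{End}(V_j\T V_k)$ be the \emph{rational $R$ matrix} \cite{Dr}, \cite{GTW}. It is a rational function of $x$ and fixes $v_j\T v_k$. The operator $R_{jk}(z_j-z_k)$ followed by the flip is a homomorphism $V_j(z_j)\T V_k(z_k)\to V_k(z_k)\T V_j(z_j)$. We have
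\begin{equation}\label{R}
R_{kj}(-x)=R_{jk}(x)^{-1},\qquad R_{jk}(x)=1+\hbar\,\Omega_{jk}/x+O(x^{-2}),
\end{equation}
where $\Omega_{jk}$ is the Casimir tensor minus the scalar $(\la_j,\la_k)$. Let $S_{jk}$ be the finite set of poles of $R_{jk}(x)$ and $R_{jk}(x)^{-1}$. The irreducibility statement above implies $S_{jk}\subset\Lambda$.

\subsection{The rational hypergeometric space}

Let $\beta=\sum l_i\al_i$ with $l_i\in\Z_{\ge0}$, and let $l=\sum l_i$. Take variables $t_1,\dots,t_l$, of which $l_i$ have color $i$. Denote the color of $t_a$ by $i_a$, abbreviate $\hbar_{i_ai_b}$ to $\hbar_{ab}$, and set
\[
\zeta_{ab}=1+\frac{\hbar_{ab}}{t_a-t_b}.
\]
Let $\Sh_\beta$ be the space of rational functions which are symmetric in the variables of each color. The space $\Sh=\bigoplus_\beta\Sh_\beta$ is an associative algebra under the shuffle product
\[
(f*g)(t)=\sum_{A\sqcup B}f(t_A)\,g(t_B)\prod_{a\in A,\;b\in B}\zeta_{ab}.
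\]
The sum is over all partitions of the variables into two sets with the required colors.

There is a homomorphism $\pi:Y^+\to\Sh$ sending $x^+_{i,r}$ to $t^r\in\Sh_{\al_i}$. It is the rational limit of the homomorphism of \cite{E}, \cite{NT}. Set $E_\al=\pi(e_\al)$. Thus $E_i=1\in\Sh_{\al_i}$, and each $E_\al$ is a multiple of an iterated commutator of the $E_i$. In particular, $E_\al$ is invariant under a simultaneous translation of its variables.

For $h\in\h$, let $D_h$ be multiplication by $\sum_a\al_{i_a}(h)t_a$. It is a derivation of $\Sh$. Given Drinfeld polynomials $P=(P_i)$, let $\psi$ be multiplication by $\prod_a\psi_{i_a}(t_a)$. It is an automorphism of $\Sh$.

Define the \emph{rational hypergeometric space} $\F(P)\subset\Sh$ as the span of the functions
\[
p(t)\,\prod_a\frac1{P_{i_a}(t_a)}\prod_{i_a<i_b}\frac1{t_a-t_b},
\]
where $p$ is a polynomial symmetric in each color. It is a subalgebra, because a function symmetric in $t_a,t_b$ cannot have a simple pole at $t_a=t_b$. It is stable under $D_h$. It contains $E_i$ and $\psi E_i$, and hence all $E_\al$ and $\psi E_\al$.

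\subsection{The weight function}

Let $V$ be a Yangian module with a highest vector $v$. Write $T=T(\rho^\vee)$ and $\tau=\tau(\rho^\vee)$. Define functions $w_\beta\in\Sh_\beta\T V[\la-\beta]$ by $w_0=v$ and
\begin{equation}\label{recursion}
(T-\tau+t_1+\dots+t_l)\,w_\beta=\hbar\sum_{\al>0}\al(\rho^\vee)\;E_\al*f_\al w_{\beta-\al}.
\end{equation}
Elements of $Y$ act on $V$, and the shuffle product acts on $\Sh$. For $\beta\neq0$ the operator on the left is invertible over the field of rational functions. We call the finite sum $W=\sum_\beta w_\beta$ the \emph{weight function} of $(V,v)$. For example, $w_{\al_i}(t)=x^-_i(t)v$.

By definition, a homomorphism preserving the highest vectors preserves the weight functions. Shifting the module by $z$ replaces each $t_a$ with $t_a-z$.

\begin{thm}\label{relations}
For all $h\in\h$ and all positive roots $\al$,
\begin{align}
(T(h)-\tau(h)+D_h)\,W&=\hbar\sum_{\gamma>0}\gamma(h)\;E_\gamma*f_\gamma W,\label{A}\\
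e_\al W&=W*\psi E_\al-E_\al*W.\label{B}
\end{align}
\end{thm}

\begin{proof}
In \cite[Section 4]{GTW} a series $\mathcal R^-(s)\in(Y^-\T Y^+)[[s^{-1}]]$ is constructed which conjugates the standard coproduct to the deformed Drinfeld coproduct. It has total weight zero, and its component of weight $(0,0)$ is $1$. For $J=\mathcal R^-(s)^{-1}$ and the elements $T(h)$, $e_i$, the conjugation property reads
\begin{align*}
\bigl(\Delta T(h)+s\,h\T1\bigr)J&=J\bigl(T(h)\T1+1\T T(h)+s\,h\T1\bigr),\\
(e_i\T1+1\T e_i)\,J&=J\Bigl(e_i\T1+\sum_{r\ge0}\frac{\xi_i^{(r)}(-s)}{r!}\T x^+_{i,r}\Bigr),
\end{align*}
where $\xi_i^{(r)}$ is the $r$th derivative.

Apply the first factor of $J$ to $v$, and apply $\pi$ to the second factor. By \eqref{Tx}, $\pi$ transforms $\operatorname{ad}T(h)$ into $D_h$. Hence the resulting series satisfies \eqref{A}, and \eqref{B} for simple $\al$, with $t_a$ replaced by $t_a-s$ in $D_h$ and $\psi$. The equation with $h=\rho^\vee$ determines the series uniquely. Since $E_\gamma$ and $\zeta_{ab}$ are translation invariant, the series is the expansion of $W(t_1-s,t_2-s,\dots)$ at $s=\infty$. This proves \eqref{A}, and \eqref{B} for simple roots.

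The operators $e_\al+E_\al*{}$ on $\Sh\T V$ form a representation of the positive nilpotent subalgebra of $\g$, and they commute with right multiplication by $\Sh$. Taking commutators, we obtain \eqref{B} for all $\al$.
\end{proof}

\begin{lemma}\label{product}
Let $W'$, $W''$ be the weight functions of $(V',v')$, $(V'',v'')$, and let $\psi''$ correspond to $v''$. The weight function of $(V'\T V'',v'\T v'')$ is $W''*\psi''W'$, each vector being placed in its own tensor factor.
\end{lemma}

\begin{proof}
Set $W=W''*\psi''W'$. Apply \eqref{A} to both factors:
\begin{multline*}
(T(h)\T1+1\T T(h)-\tau(h)+D_h)\,W\\
=\hbar\sum_{\al>0}\al(h)\bigl(E_\al*f_\al W''*\psi''W'+W''*\psi''E_\al*\psi''f_\al W'\bigr).
\end{multline*}
By \eqref{B}, $W''*\psi''E_\al=E_\al*W''+e_\al W''$. So the expression in parentheses equals $E_\al*\Delta(f_\al)W+(f_\al\T e_\al)W$. In view of \eqref{DT}, $W$ satisfies \eqref{recursion}.
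\end{proof}

The denominators produced by the recursion cancel.

\begin{lemma}\label{poles}
Let $P$ be the Drinfeld polynomials of $v\in V(z)$. The weight function of $V(z)$ belongs to $\F(P)\T V(z)$, and its numerator is polynomial in $z$.
\end{lemma}

\begin{proof}
By Lemma \ref{product} it suffices to treat one irreducible module $V$. We use induction on $\beta>0$. Let $\bar w$ be the image of $w_\beta$ in $(\Sh/\F(P))\T V$. Let $N\subset V[\la-\beta]$ be the smallest subspace such that $\bar w\in(\Sh/\F(P))\T N$.

By the induction hypothesis, the right-hand sides of \eqref{A} and \eqref{B} in degree $\beta$ have coefficients in $\F(P)$. Hence $TN\subset N$ and $e_iN=0$ for all $i$. By \eqref{Tx}, all $x^+_{i,r}$ annihilate $N$. Since $V$ is irreducible and $\beta\ne0$, we get $N=0$.
\end{proof}

\subsection{Residues of the weight function}

Let $\bi=(i_1,\dots,i_l)$ be a sequence of colors and $\beta=\sum_a\al_{i_a}$. For a function $F(t_1,\dots,t_l)$ holomorphic near the poles of the currents, set
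\[
x_\bi[F]=\frac1{(2\pi\ii\hbar)^l}\oint F(t)\,x^-_{i_1}(t_1)\cdots x^-_{i_l}(t_l)\,d^lt,
\]
where each variable goes around these poles. This operator depends only on a finite jet of $F$ at finitely many points, and $x_\bi[t_1^{r_1}\cdots t_l^{r_l}]=x^-_{i_1,r_1}\cdots x^-_{i_l,r_l}$.

\begin{lemma}\label{residues}
In the module $V(z)$, for every polynomial $F$,
\[
\frac1{(2\pi\ii\hbar)^l}\oint_{|t_1|\gg\dots\gg|t_l|\gg1}\frac{F(t)\,w_\beta(t)}{\prod_{a<b}\zeta_{ab}}\,d^lt=x_\bi[F]\,v .
\]
\end{lemma}

\begin{proof}
First we show that the integral vanishes if $w_\beta$ is replaced by $E_i*f$ with $f\in\F(P)$. Consider the term of $E_i*f$ in which $E_i$ takes the variable $t_c$. The integrand depends on $t_c$ only through $F\prod_{a<c}\zeta_{ca}/\zeta_{ac}$. This is holomorphic inside the contour of $t_c$, so the term contributes zero.

The same then holds for $E_\al*f$. By \eqref{recursion}, multiplying $F$ by $t_1+\dots+t_l$ applies the operator $\tau-T$ to the left-hand side. By \eqref{Tx}, it has the same effect on the right-hand side. So we may assume that $F$ does not depend on $t_1$.

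Sending one variable of color $i$ to infinity is a derivation of the algebra generated by the $E_j$. It maps $E_j$ to the scalar $\delta_{ij}$, and therefore annihilates $E_\al$ for nonsimple $\al$. From \eqref{recursion} we obtain by induction
\[
w_\beta(t)=\hbar\,t_1^{-1}f_{i_1}w_{\beta-\al_{i_1}}(t_2,\dots,t_l)+O(t_1^{-2}),\qquad t_1\to\infty.
\]
Now integrate over $t_1$ and use induction on $l$.
\end{proof}

\section{Modules over the quantum loop algebra}\label{quantum section}

In this section $\hbar\notin\Q$ and $q=e^{\pi\ii\hbar}$.

\subsection{The Hopf algebra $U_q(L\g)$}

Let $X^\pm_{i,k}$, $k\in\Z$, be the Drinfeld generators of $U=U_q(L\g)$, in the conventions of \cite{GT1}. We write $X_{i,k}=X^-_{i,k}$ and $y=e^{2\pi\ii t}$. On a finite-dimensional module, the two Cartan currents of color $i$ are the expansions of one rational function of $y$. Likewise, $\sum_{k>0}X_{i,k}y^{-k}$ and $-\sum_{k\le0}X_{i,k}y^{-k}$ are the expansions of one rational function of $y$, which we denote by $X_i(t)$. For a Laurent polynomial $p=\sum c_ky^k$ set
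\begin{equation}\label{Xp}
X_i[p]=\sum_kc_kX_{i,k}=\sum_{y\in\C^\times}\Res\;p\,X_i(t)\,\frac{dy}y .
\end{equation}

We use the Drinfeld--Jimbo coproduct, in the convention of \cite{H}. We need three of its standard properties, see \cite{Da}, \cite{H}. First, a tensor product of highest vectors is a highest vector, and the eigenvalues of the Cartan currents multiply. Second, if $v''$ is a highest vector with eigenvalues $\Psi_i(t)$, then for every vector $u$ of another module
\begin{equation}\label{C1}
X_i(t)(u\T v'')=\Psi_i(t)\,X_i(t)u\T v''+u\T X_i(t)v''.
\end{equation}
Third, if $U_\gamma$ denotes the subspace of weight $\gamma$, then
\begin{equation}\label{C2}
\Delta X_{i,k}\in1\T X_{i,k}+\sum_{\gamma\ge0}U\T U_\gamma .
\end{equation}

\subsection{The functor of Gautam and Toledano Laredo}\label{functor section}

We call $z\in\C^n$ \emph{nonresonant} if the additive group generated by $\Lambda$ and the differences $z_j-z_k$ contains no nonzero integer. For instance, all points of $\Lambda^n$ are nonresonant. We call $z$ \emph{generic} if it is nonresonant and $z_j-z_k\notin\Lambda$ for $j\ne k$. Generic points form the complement of countably many hyperplanes.

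Let $z$ be nonresonant. Then $\Xi$ is stable under $\Lambda$, and no two of its points differ by a nonzero integer. We use the following results of \cite{GT1}.

Consider the Yangian modules whose composition factors have Drinfeld polynomials with roots in $\Xi$. They form a category closed under tensor products, and on such modules the poles of $x_i^\pm(u)$ and $\xi_i(u)^{\pm1}$ lie in $\Xi$. For a module $V$ of this category set
\[
g_i^\pm(u)=\lim_{N\to\infty}N^{\mp\hbar\xi_{i,0}}\prod_{m=1}^N\xi_i(u\pm m),\qquad
X^\pm_{i,k}=c_i^\pm\oint e^{2\pi\ii ku}g_i^\pm(u)\,x_i^\pm(u)\,du,
\]
where the contour consists of small circles around the poles of $x_i^\pm(u)$. The $c^\pm_i$ are nonzero constants, and only the products $c_i^+c_i^-$ are prescribed. These formulas define a $U$ module $\G(V)$ on the vector space $V$. The functor $\G$ is an equivalence onto the analogous category of $U$ modules attached to $e^{2\pi\ii\Xi}$. In particular, $V$ and $\G(V)$ have the same submodules. A highest vector of $V$ is a highest vector of $\G(V)$, with eigenvalues
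\begin{equation}\label{Psi}
\Psi_i(t)=\prod_{P_i(c)=0}\frac{\sin\pi(t-c+\hbar_{ii})}{\sin\pi(t-c)}.
\end{equation}
Roots are always counted with multiplicity.

We choose $c_i^-=\Gamma(1+\hbar_{ii})/(2\pi\ii\hbar\,\Gamma(1-\hbar_{ii}))$. Let $P$ be the Drinfeld polynomials of $v\in V(z)$. For a word $\theta=X_{i_1,k_1}\cdots X_{i_l,k_l}$ set
\begin{gather*}
\varphi_i(t)=\prod_{P_i(c)=0}\frac{\Gamma(1+c-t)}{\Gamma(1+c-\hbar_{ii}-t)},\\
F_\theta(t)=\prod_ae^{2\pi\ii k_at_a}\varphi_{i_a}(t_a)\prod_{a<b}\frac{\Gamma(1+t_b-t_a-\hbar_{ab})}{\Gamma(1+t_b-t_a+\hbar_{ab})}.
\end{gather*}

\begin{lemma}\label{words}
Let $z$ be nonresonant. Then $F_\theta$ is holomorphic near $\Xi^l$, and $\theta v=x_\bi[F_\theta]\,v$ in $\G(V(z))$.
\end{lemma}

\begin{proof}
The first claim follows from the definition of nonresonance. The relation between $\xi_i(u)$ and $x_j^-(t)$ in the Yangian gives
\[
\xi_i(u)\,x_\bi[F]\,v=x_\bi\Bigl[F\,\psi_i(u)\prod_b\frac{u-t_b-\hbar_{ii_b}}{u-t_b+\hbar_{ii_b}}\Bigr]v .
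\]
Replace $u$ by $u-m$ and multiply over $m\geq1$. By the Gauss product formula, $g_i^-(u)$ multiplies $F$ by
\[
\varphi_i(u)\prod_b\frac{\Gamma(1+t_b-u-\hbar_{ii_b})}{\Gamma(1+t_b-u+\hbar_{ii_b})}.
\]
The operator $x^-_{i_1}(u)$ adds a new first variable $t_1$ with the factor $\hbar/(u-t_1)$. Hence the integration over $u$ in $X_{i_1,k_1}$ sets $u=t_1$. The factor with $b=1$ becomes a constant, which is cancelled by $c^-_{i_1}$. The Lemma follows by induction on $l$.
\end{proof}

\section{Hypergeometric integrals and their properties}

\subsection{The qKZ and dynamical equations}\label{equation section}

For $\mu\in\h$, let $\kappa_m$ be the operator $\exp(\mu-\la_m(\mu))$ acting in the factor $V_m$. The \emph{qKZ equation} for a function $I(z)$ with values in $V_1\T\dots\T V_n$ is
\begin{equation}\label{qKZ}
I(z_1,\dots,z_m-1,\dots,z_n)=H_m(z)\,I(z),\qquad m=1,\dots,n,
\end{equation}
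where
\begin{multline*}
H_m(z)=R_{m,m-1}(z_m-z_{m-1}-1)\cdots R_{m,1}(z_m-z_1-1)\\
\times\kappa_m\,R_{m,n}(z_m-z_n)\cdots R_{m,m+1}(z_m-z_{m+1}).
\end{multline*}
Any other nonzero step reduces to this one by rescaling $z$ and $\hbar$.

The \emph{dynamical equation} is the following system in $\mu$, where $\partial_h$ is the derivative along $h\in\h$ and $T(h)$ acts in $V(z)$:
\begin{equation}\label{dyn}
\partial_hI=\Bigl(\tau(h)-T(h)+\hbar\sum_{\al>0}\frac{\al(h)}{e^{-\al(\mu)}-1}\,f_\al e_\al\Bigr)I .
\end{equation}
Up to normalization and terms which are scalar on weight spaces, this is the trigonometric Casimir connection. It is flat \cite{TL}. For $gl(N)$ it was introduced by Tarasov and Varchenko, see \cite{TV3}.

Until the final Remarks we assume that $\Real\al_i(\mu)<0$ for all $i$.

\subsection{The hypergeometric pairing}

In this subsection $\hbar\ne0$ and $z\in\C^n$ are arbitrary, and $\theta=X_{i_1,k_1}\cdots X_{i_l,k_l}$ is a formal word. Define the \emph{phase function} $\Phi_\theta=e^{\sum_a\al_{i_a}(\mu)t_a}F_\theta/\prod_{a<b}\zeta_{ab}$. Explicitly,
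\begin{equation}\label{phase}
\begin{gathered}
\Phi_\theta=\prod_ae^{(\al_{i_a}(\mu)+2\pi\ii k_a)t_a}\,\varphi_{i_a}(t_a)\prod_{a<b}K_{ab}(t_b-t_a),\\
K_{ab}(x)=\frac{x\,\Gamma(x-\hbar_{ab})}{\Gamma(x+1+\hbar_{ab})}.
\end{gathered}
\end{equation}

Let $C(r)$ be the counterclockwise boundary of the $r$-neighborhood of the ray $[0,+\infty)$. Let $f\in\Sh$ have poles only on hyperplanes of the form $t_a=\mathrm{const}$ or $t_a-t_b=\mathrm{const}$. Let $f_\beta$ be its component of degree $\beta=\sum_a\al_{i_a}$. Define the \emph{hypergeometric pairing}
\begin{equation}\label{pairing}
\langle f,\theta\rangle_z=\frac1{(2\pi\ii\hbar)^l}\int_{C(r_1)\times\dots\times C(r_l)}\Phi_\theta(t)\,f_\beta(t)\,d^lt,
\end{equation}
where $r_l$ and all differences $r_a-r_{a+1}$ are sufficiently large.

On this contour, the numbers $-t_a$ and $t_b-t_a$, $a<b$, stay far from the ray $(-\infty,0]$. For $x$ far from that ray, Stirling's formula and the reflection formula give
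\begin{equation}\label{stirling}
|\Gamma(x+c)/\Gamma(x+c')|\le\mathrm{const}\cdot|x|^{\Real(c-c')}.
\end{equation}
So the integrand decays exponentially. The integral converges and does not depend on the radii. We extend the pairing linearly in $\theta$.

The pairing is a twisted trace on the shuffle algebra. Write $f^+(t)=f(t_1+1,t_2+1,\dots)$.

\begin{lemma}\label{trace}
Let $f\in\Sh_\gamma$ and $g\in\Sh$ have poles as above. Then
\[
\langle f*g,\theta\rangle_z=e^{\gamma(\mu)}\,\langle g*\psi f^+,\theta\rangle_z .
\]
\end{lemma}

\begin{proof}
We have
\[
\varphi_i(t+1)=\psi_i(t)\varphi_i(t),\qquad
K_{ab}(x+1)\Bigl(1+\frac{\hbar_{ab}}{x+1}\Bigr)=K_{ab}(x)\Bigl(1-\frac{\hbar_{ab}}x\Bigr).
\]
Fix a partition $A\sqcup B$ of the variables. By these identities, the substitution $t_a\mapsto t_a+1$, $a\in A$, transforms
\[
\Phi_\theta\prod_{a\in A,\,b\in B}\zeta_{ab}\qquad\text{into}\qquad
e^{\gamma(\mu)}\,\Phi_\theta\prod_{a\in A}\psi_{i_a}(t_a)\prod_{a\in A,\,b\in B}\zeta_{ba}.
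\]
This holds for both relative orders of $a$ and $b$. The contours are far from each other and from the poles, so the shifted contours can be moved back. Summing over the partitions proves the Lemma.
\end{proof}

Let $W$ be the weight function of $V(z)$. Define the \emph{hypergeometric integral}
\[
I(\theta)=I(\theta;z,\mu)=\langle W,\theta\rangle_z .
\]
By Lemma \ref{poles} it is well defined, entire in $z$, and holomorphic in $\mu$.

\begin{thm}\label{solutions}
For every $\hbar\ne0$ and every word $\theta$, the function $I(\theta)$ satisfies the qKZ equation \eqref{qKZ} and the dynamical equation \eqref{dyn}.
\end{thm}

\begin{proof}
We identify the vector spaces obtained by permuting the factors, and indicate the order of the factors by a subscript. The phase function does not depend on the order, and homomorphisms preserve weight functions. Hence
\begin{equation}\label{exchange}
I_{\dots\T V_k(z_k)\T V_j(z_j)\T\cdots}=R_{jk}(z_j-z_k)\,I_{\dots\T V_j(z_j)\T V_k(z_k)\T\cdots}.
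\end{equation}

Let $V'$ be the product of all factors other than $V''=V_m(z_m)$, and let $\tilde z$ be obtained from $z$ by replacing $z_m$ with $z_m-1$. Then $\psi=\psi'\psi''$, and $\langle\psi''f,\theta\rangle_z=\langle f,\theta\rangle_{\tilde z}$ by the functional equation of $\varphi_i$. On the component of $W''$ of degree $\gamma$, the operator $\kappa_m$ acts by $e^{-\gamma(\mu)}$. Lemmas \ref{product} and \ref{trace} give
\begin{align*}
\kappa_mI_{V'\T V_m(z_m)}&=\kappa_m\langle W''*\psi''W',\theta\rangle_z
=\langle\psi''(W'*\psi'W''^+),\theta\rangle_z\\
&=\langle W'*\psi'W''^+,\theta\rangle_{\tilde z}=I_{V_m(z_m-1)\T V'}.
\end{align*}
Now move the factor $V_m$ to the last place by \eqref{exchange}, apply this identity, and move the factor from the first place back to the $m$th. The result is \eqref{qKZ}.

Since $E_\al^+=E_\al$, formula \eqref{B} and Lemma \ref{trace} give
\[
e_\al I(\theta)=(e^{-\al(\mu)}-1)\,\langle E_\al*W,\theta\rangle_z .
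\]
Also $\partial_hI(\theta)=\langle D_hW,\theta\rangle_z$. Pairing \eqref{A} with $\theta$, we obtain \eqref{dyn}.
\end{proof}

\subsection{The hypergeometric map}\label{map section}

From now on $\hbar\notin\Q$.

Let $z$ be nonresonant. By \eqref{Tx}, the operator $\tau(\mu)-T(\mu)$ acts on $x_\bi[F]v$ by multiplying $F$ by $\sum_a\al_{i_a}(\mu)t_a$. Such vectors span an irreducible module, and the coproduct \eqref{DT} is triangular. Hence the eigenvalues of $\tau(\mu)-T(\mu)$ on $V(z)[\la-\beta]$ have the form
\begin{equation}\label{exponents}
\epsilon(\mu)=\sum_a\al_{i_a}(\mu)\,t^0_a,\qquad t^0\in\Xi^l .
\end{equation}
By nonresonance, two such linear forms never differ by a nonzero element of the root lattice.

In the coordinates $e^{\al_i(\mu)}$, equation \eqref{dyn} is a flat connection on the unit polydisc with logarithmic poles on the coordinate hyperplanes. Therefore it has a unique weight-preserving fundamental solution
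\begin{equation}\label{U}
\U(z,\mu)=B\cdot e^{\tau(\mu)-T(\mu)},
\end{equation}
where $B$ is holomorphic on the polydisc and $B(0)=1$. By uniqueness, $\U$ preserves Yangian submodules and induces solutions of the same form on subquotients.

\begin{thm}\label{leading}
Let $z$ be nonresonant. Then $I(\theta)=\U(z,\mu)\,\theta v$, where $\theta v$ is computed in $\G(V(z))$.
\end{thm}

\begin{proof}
Evaluate the integral by residues in the order $t_l,t_{l-1},\dots,t_1$. Suppose that $t_{a+1},\dots,t_l$ have been fixed at poles. By \eqref{phase} and Lemma \ref{poles}, the poles inside the contour of $t_a$ are among the points
\[
c+m\quad(P_{i_a}(c)=0),\qquad t_b-\hbar_{ab}+m\quad(b>a),\qquad m\in\Z_{\ge0}.
\]
So the iterated residues are taken at points $t^0+m$, where $m\in\Z^l_{\ge0}$ and $t^0$ lies in a finite subset of $\Xi^l$. The orders of the poles are bounded independently of $m$. At a fixed distance from the poles, the integrand without its exponential factor grows at most polynomially. Hence the series of residues converges absolutely to the integral.

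The residue at $t^0+m$ is the product of $e^{\epsilon(\mu)}\prod_ae^{m_a\al_{i_a}(\mu)}$, with $\epsilon$ as in \eqref{exponents}, and a polynomial in $\mu$ of bounded degree. Thus $I(\theta)$ is a finite combination of functions $e^{\epsilon(\mu)}$ times monomials in $\mu$, with coefficients holomorphic on the polydisc. Such an expansion is unique, since distinct exponents $\epsilon$ are distinct modulo the root lattice. Call the expression obtained by evaluating the coefficients at the origin the initial part.

The initial part of $I(\theta)$ is the sum of the residues with $m=0$. These are the residues which compute the integral in Lemma \ref{residues}, taken for $F=e^{\sum\al_{i_a}(\mu)t_a}F_\theta$. They depend only on finitely many jets of $F$, so $F$ may be replaced by a polynomial. By Lemmas \ref{residues} and \ref{words}, the initial part is
\[
x_\bi[F]\,v=e^{\tau(\mu)-T(\mu)}\,\theta v .
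\]
By Theorem \ref{solutions}, $I(\theta)=\U u$ for a constant vector $u$. By \eqref{U}, its initial part is $e^{\tau(\mu)-T(\mu)}u$. Hence $u=\theta v$.
\end{proof}

\begin{example}
Suppose that $\eta=\la-\beta$ lies in the Weyl group orbit of $\la$. The weight space is one-dimensional, and $f_\al e_\al$ acts on it by $\max(0,-(\eta,\al))$. Theorem \ref{leading} evaluates the integral:
\[
I(\theta)=\prod_{\al>0,\;(\eta,\al)<0}(1-e^{\al(\mu)})^{\hbar(\eta,\al)}\;e^{\tau(\mu)-T(\mu)}\,\theta v .
\]
For the vector representation of $sl(3)$, with $P_1=u$, $P_2=1$ and $\theta=X_{2,0}X_{1,0}$, we have $w_\beta=\hbar^2f_2f_1v/(t_2(t_1-t_2))$. Summing the residues by the binomial theorem gives
\[
I(\theta)=\frac{e^{\hbar\al_2(\mu)/2}}{\Gamma(1-\hbar)^2}\,(1-e^{\al_2(\mu)})^{-\hbar}\,(1-e^{(\al_1+\al_2)(\mu)})^{-\hbar}\,f_2f_1v,
\]
in agreement with the general formula.
\end{example}

For a permutation $\si$ of $\{1,\dots,n\}$ and any $z\in\C^n$, set
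\[
V_q^\si(z)=\G(V_{\si(1)}(z_{\si(1)}))\T\dots\T\G(V_{\si(n)}(z_{\si(n)})).
\]
Denote the product of the highest vectors again by $v$. The shift by $z_j$ multiplies the action of $X^\pm_{i,k}$ on $\G(V_j)$ by $e^{2\pi\ii kz_j}$. So $V_q^\si(z)$ is a holomorphic $\Z^n$-periodic family of modules. We omit $\si$ from the notation when it is the identity.

\begin{thm}\label{map}
There is a unique linear map
\[
\qKZ_\si(z):\;V^\si_q(z)\to V(z),
\]
meromorphic in $z\in\C^n$, which sends $\theta v$ to $I(\theta)$ for every word $\theta$. It is an isomorphism for generic $z$ and satisfies \eqref{qKZ} and \eqref{dyn}. Every meromorphic solution of the qKZ equation is a linear combination of the integrals $I(\theta)$ with $\Z^n$-periodic meromorphic coefficients.
\end{thm}

\begin{proof}
Let $z$ be generic. Then $V(z)$ is irreducible, and so is $\G(V(z))$. By \eqref{Psi}, the highest vectors of $V_q^\si(z)$ and $\G(V(z))$ have the same eigenvalues. So $\G(V(z))$ is a subquotient of $V_q^\si(z)$. The dimensions agree, so there is an isomorphism $J_\si(z):V^\si_q(z)\to\G(V(z))$ fixing $v$. By Theorem \ref{leading}, the isomorphism
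\begin{equation}\label{UJ}
\qKZ_\si(z)=\U(z,\mu)\,J_\si(z)
\end{equation}
sends $\theta v$ to $I(\theta)$.

Choose words $\theta$ such that the vectors $\theta v$ form a basis at one generic point. Both $\theta v$ and $I(\theta)$ are entire in $z$, so the map extends meromorphically. The relations $\theta v\mapsto I(\theta)$ hold for all words on a dense set, hence identically. The vectors $\theta v$ are periodic in $z$ and independent of $\mu$. By Theorem \ref{solutions}, the map therefore satisfies both equations. Finally, if $I$ is any meromorphic solution of \eqref{qKZ}, then $\qKZ_\si^{-1}I$ is periodic.
\end{proof}

We call $\qKZ_\si$ the \emph{hypergeometric map}. Let $R^q_{\si'\si}(z):V_q^\si(z)\to V_q^{\si'}(z)$ be the \emph{trigonometric $R$ matrix}, that is, the meromorphic family of homomorphisms fixing $v$. By construction,
\begin{equation}\label{Rq}
\qKZ_\si(z)=\qKZ_{\si'}(z)\,R^q_{\si'\si}(z).
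\end{equation}

\subsection{Asymptotics}\label{asymptotic section}

As vector spaces, $V_q(z)$ and $V(z)$ both equal $V_1\T\dots\T V_n$. Fix a weight $\eta$, and let $\det$ and $\tr$ refer to the subspace of weight $\eta$. Set
\[
\mathcal E(z,\mu)=\exp\bigl(\tr(\tau(\mu)-T(\mu))\bigr)\prod_{\al>0}(1-e^{\al(\mu)})^{-\hbar\tr(f_\al e_\al)} .
\]
Fix an integer $L\ge2$ greater than the height of $\la-\eta'$ for every weight $\eta'$ of $V(z)$.

\begin{lemma}\label{zone}
Let $z^0\in\C^n$ be arbitrary. Define $\delta\in\Z^n$ by $\delta_{\si(j)}=-L^j$. For all large integers $N$, the map $\qKZ_\si$ is holomorphic and invertible at $z=z^0+N\delta$. If $\si$ is the identity, then as $N\to\infty$,
\[
\det\qKZ(z)=\mathcal E(z,\mu)\prod_{j<k}(z_j-z_k)^{-\hbar\tr\Omega_{jk}}\,(1+o(1)).
\]
\end{lemma}

\begin{proof}
The argument applies to any order of the factors in the Yangian module $V(z)$. So after renumbering we may assume that $\si$ is the identity.

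\emph{Step 1: a basis.} For each $j$ choose words $\theta_j$ such that the vectors $\theta_jv_j$ form a basis of $\G(V_j)$. Consider the vectors
\[
u=\theta_n(\cdots\theta_2(\theta_1v_1\T v_2)\cdots\T v_n)\in V_q(z).
\]
By \eqref{C2}, $\theta_j(u'\T v_j)$ equals $u'\T\theta_jv_j$ plus terms whose last factor has higher weight. So for every $z$ the vectors $u$ form a basis, related to the basis $\bigotimes_j\theta_jv_j$ by a holomorphic unitriangular matrix.

\emph{Step 2: an integral for $\qKZ(z)u$.} Put $\theta=\theta_n\cdots\theta_1$. Let $A_j$ be the set of positions occupied by $\theta_j$ in this word. Put $\beta_j=\sum_{a\in A_j}\al_{i_a}$ and $\beta=\sum_j\beta_j$. Let $\Psi^{(k)}_i$ and $\varphi^{(k)}_i$ be the factors of $\Psi_i$ and $\varphi_i$ coming from $V_k(z_k)$. We claim that for large $N$ and generic $z$ near $z^0+N\delta$,
\begin{equation}\label{separated}
\qKZ(z)\,u=\frac1{(2\pi\ii\hbar)^l}\int\Phi_\theta(t)\,w_\beta(t)\prod_{j<k}\;\prod_{a\in A_j}\Psi^{(k)}_{i_a}(t_a)^{-1}\;d^lt .
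\end{equation}
Here $t_a$ runs over $N\delta_j+C(r_a)$ for $a\in A_j$, and the radii are large but independent of $N$.

For generic $z$ the sets $z_j+\Lambda+\Z$ are disjoint. Take a finite set $\Xi_0\subset\Xi$ which contains, modulo $\Z$, the coordinates of all residue points in the proof of Theorem \ref{leading}, and all poles of the currents on partial tensor products of $V_q(z)$. For $a\in A_j$, choose a Laurent polynomial $p_a$ in $e^{2\pi\ii t}$ with the following jets of sufficiently high order. At the points of $\Xi_0\cap(z_m+\Lambda)$ with $m\le j$, it agrees with $e^{2\pi\ii k_at}\prod_{k>j}\Psi_{i_a}^{(k)}(t)^{-1}$. At the other points of $\Xi_0$ it vanishes.

By \eqref{Xp} and \eqref{C1}, for any vector $u'$ in the product of the first $j$ factors,
\[
X_{i_a}[p_a]\,(u'\T v_{j+1}\T\dots\T v_n)=(X_{i_a,k_a}u')\T v_{j+1}\T\dots\T v_n .
\]
Hence $u=\tilde\theta v$ with $\tilde\theta=X_{i_1}[p_1]\cdots X_{i_l}[p_l]$, and $\qKZ(z)u=I(\tilde\theta)$. In the residue expansion of $I(\tilde\theta)$, a term vanishes if some $t_a$, $a\in A_j$, lies in $z_k+\Lambda+\Z$ with $k>j$.

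On the other hand, the reflection formula gives
\begin{equation}\label{reflected}
\frac{\varphi^{(k)}_i(t)}{\Psi^{(k)}_i(t)}=\prod_c\frac{\Gamma(t-c+\hbar_{ii})}{\Gamma(t-c)},
\end{equation}
where $c$ runs over the roots of the $i$th Drinfeld polynomial of $V_k(z_k)$. If $a\in A_j$ and $k>j$, these roots and the poles of \eqref{reflected} lie far to the left of the contour of $t_a$. The poles coming from the factors $V_m(z_m)$ with $m\le j$, and from the variables $t_b$ with $b>a$, lie inside it. So the residue expansion of the right-hand side of \eqref{separated} consists of exactly the remaining terms of $I(\tilde\theta)$. This proves \eqref{separated}.

The right-hand side of \eqref{separated} is holomorphic in a full neighborhood of $z^0+N\delta$. By Step 1, so is $\qKZ(z)$.

\emph{Step 3: the limit.} Set $z=z^0+N\delta$ and $t_a=N\delta_j+s_a$ for $a\in A_j$. Put $\eta_j=\la_j-\beta_j$. For $j<k$, three kinds of gamma factors in \eqref{separated} join the groups $j$ and $k$. They are asymptotic to powers of $z_j-z_k$, with the following exponents:
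\[
\begin{array}{lll}
K_{ab}(t_b-t_a),&a\in A_k,\ b\in A_j:&-\hbar(\al_{i_a},\al_{i_b}),\\[2pt]
\varphi^{(j)}_{i_a}(t_a),&a\in A_k:&\phantom{-}\hbar(\al_{i_a},\la_j),\\[2pt]
\varphi^{(k)}_{i_b}(t_b)/\Psi^{(k)}_{i_b}(t_b),\quad&b\in A_j:&\phantom{-}\hbar(\al_{i_b},\la_k).
\end{array}
\]
The total exponent is $\hbar((\la_j,\la_k)-(\eta_j,\eta_k))$.

By Lemma \ref{product}, $w_\beta$ is a sum over the distributions of the variables among the factors $V_j$. Suppose that $V_j$ receives a set $A\not\subset A_j$. By the choice of $L$, the sum $\sum_{a\in A}(t_a-z_j)$ grows linearly in $N$. Formula \eqref{recursion} then shows that this term tends to zero for almost all $s$: the last operator to be inverted tends to infinity, and all other factors have finite limits. So only the term in which each $V_j$ receives $A_j$ survives. It tends to the tensor product of the weight functions of the modules $V_j(z_j^0)$ in the variables $s_{A_j}$.

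We may pass to the limit under the integral. Indeed, let $x$ be one of the differences $t_a-t_b$ or $t_a-c$ occurring in the integrand, and suppose that it depends on $N$. It is bounded away from zero on the contour. Hence both $|x|/N$ and $N/|x|$ are at most $\mathrm{const}\cdot(1+|s|)$. Since $w_\beta$ has a finite limit, the degree in $N$ of its numerator is at most that of its denominator. By Lemma \ref{poles}, $w_\beta$ is therefore bounded by a polynomial in $|s|$, uniformly in $N$. By \eqref{stirling}, so are the gamma factors divided by the powers above. The exponential factor gives an integrable majorant.

Theorem \ref{leading}, applied to each module $V_j(z^0_j)$ with its solution $\U_j$, now gives
\[
\qKZ(z)\,u=e^{N\sum_j\delta_j\beta_j(\mu)}\prod_{j<k}(z_j-z_k)^{\hbar((\la_j,\la_k)-(\eta_j,\eta_k))}
\Bigl(\bigotimes_j\U_j(z_j^0,\mu)\,\theta_jv_j+o(1)\Bigr).
\]
The limit vectors form a basis, so $\qKZ(z)$ is invertible for large $N$.

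Finally, $e^{N\delta_j\beta_j(\mu)}\U_j(z_j^0,\mu)=\U_j(z_j,\mu)$ on $V_j[\eta_j]$. The terms of $\Omega_{jk}$, $T(\mu)$ and $f_\al e_\al$ which change the weights of individual factors have trace zero. Taking traces in \eqref{dyn}, we get $\det\bigotimes_j\U_j(z_j,\mu)=\mathcal E(z,\mu)$. Together with Step 1, this gives the asymptotics of the determinant.
\end{proof}

\subsection{Singularities and the determinant}

For a permutation $\si$, let $\mathcal D_\si\subset\C^n$ be the union of the hyperplanes
\[
z_j-z_k+m=c,\qquad j<k,\quad c\in S_{jk},\quad m\in\Z,
\]
where $m>0$ if $j$ precedes $k$ in the sequence $\si(1),\dots,\si(n)$, and $m\le0$ otherwise.

\begin{thm}\label{singularities}
Let $\hbar\notin\Q$.

i) The map $\qKZ_\si$ is holomorphic and invertible at $z^0$ if and only if $z^0\notin\mathcal D_\si$.

ii) Suppose that $z^0$ lies on exactly one hyperplane $z_j-z_k+m=c$ of $\mathcal D_\si$. Then near $z^0$,
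\[
\qKZ_\si(z)=M_1(z)\,R_{jk}(z_j-z_k+m)^{\pm1}\,M_2(z),
\]
where $M_1,M_2$ are holomorphic and invertible, and the sign is plus if and only if $m>0$.

iii) For every $z^0\in\C^n$ there is a permutation $\si'$ such that $\qKZ_\si(z)=M(z)\,R^q_{\si'\si}(z)$, with $M$ holomorphic and invertible at $z^0$.
\end{thm}

\begin{proof}
Pass from $z$ to $z+N\delta$ by unit steps. First decrease $z_{\si(n)}$, then $z_{\si(n-1)}$, and so on. By \eqref{qKZ},
\[
\qKZ_\si(z+N\delta)=H(z)\,\qKZ_\si(z),
\]
where $H(z)$ is a product of $R$ matrices and operators $\kappa_m$. For large $N$ the left-hand side is holomorphic and invertible at $z^0$, by Lemma \ref{zone}.

Fix $j<k$ and put $x=z_j-z_k$. If $j$ precedes $k$, then $z_k$ moves first. By \eqref{R}, it contributes to $H$ the factors $R_{jk}(x+m)^{-1}$, $m=1,2,\dots$, once each. If $k$ precedes $j$, then $z_j$ moves first and contributes $R_{jk}(x+m)$, $m=0,-1,\dots$, once each. In both cases the later motion of the other variable contributes factors with $|m|\ge N$. These are holomorphic and invertible at $z^0$ for large $N$.

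So $H$ has no singular factor if $z^0\notin\mathcal D_\si$, and it has exactly one in case ii). This proves ii) and the sufficiency in i). The points described in ii) are singular and dense in $\mathcal D_\si$. The singular set is closed, which completes the proof of i).

To prove iii), divide the indices into classes according to $z_j^0$ modulo $\Lambda+\Z$. Within a class write $z^0_j\in c_0+m_j+\Lambda$, with a common $c_0$ and $m_j\in\Z$. The $m_j$ are unique because $\hbar\notin\Q$. Order each class by decreasing $m_j$, breaking ties by increasing $j$. For any $\si'$ compatible with these orders, $z^0\notin\mathcal D_{\si'}$. Now apply i) and \eqref{Rq}.
\end{proof}

By \eqref{R}, on the subspace of weight $\eta$ we have
\[
\det R_{jk}(x)=\prod_{c\in S_{jk}}(x-c)^{m_{jk}(c)}
\]
for some integers $m_{jk}(c)$, where $\sum_cm_{jk}(c)=0$ and $\sum_cc\,m_{jk}(c)=-\hbar\tr\Omega_{jk}$.

\begin{thm}\label{determinant}
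On the subspace of weight $\eta$,
\[
\det\qKZ(z)=\mathcal E(z,\mu)\prod_{j<k}\;\prod_{c\in S_{jk}}\Gamma(z_j-z_k-c+1)^{-m_{jk}(c)} .
\]
\end{thm}

\begin{proof}
Under the shift $z_m\mapsto z_m-1$, the function $\mathcal E$ is multiplied by $\det\kappa_m$. So both sides are multiplied by $\det H_m(z)$, and their ratio is $\Z^n$-periodic. By Lemma \ref{zone} and Stirling's formula, the ratio tends to $1$ along every sequence $z^0+N\delta$. Hence it equals $1$.
\end{proof}

\subsection{Submodules and factor modules}\label{submodule section}

Let $z^0$ be nonresonant. The modules $V(z^0)$ and $V_q^\si(z^0)$ may be reducible, and $\qKZ_\si$ may have a pole or a kernel at $z^0$. Choose $z'\in\C^n$ with distinct coordinates. Let $\mathrm{Res}$ be the first nonzero Laurent coefficient of $\qKZ_\si(z^0+\varepsilon z')$ at $\varepsilon=0$. If $\qKZ_\si$ is holomorphic at $z^0$, this is its value.

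\begin{thm}\label{functorial}
The kernel of $\mathrm{Res}$ is a $U_q(L\g)$ submodule of $V^\si_q(z^0)$. The map $\mathrm{Res}$ sends $U_q(L\g)$ submodules onto Yangian submodules of $V(z^0)$.

Let $M'\subset M\subset V_q^\si(z^0)$ be submodules such that $M/M'$ is irreducible, with highest vector $v'$. Suppose that $Z=\mathrm{Res}\,M/\mathrm{Res}\,M'$ is nonzero. Then $Z$ is an irreducible Yangian module, $M/M'\simeq\G(Z)$, and the induced map $M/M'\to Z$ is
\[
\theta v'\mapsto e^{\tau(\mu)-\tau_Z(\mu)}\,I_Z(\theta).
\]
Here $I_Z$ and $\tau_Z$ are the hypergeometric integral and the eigenvalue of $T$ for a suitably normalized highest vector of $Z$.
\end{thm}

\begin{proof}
The currents on $V(z)$ have poles on finitely many hyperplanes $u=z_j+c$, $c\in\Lambda$. So the formulas of Section \ref{functor section} define a holomorphic family of modules $\G(V(z))$ near $z^0$. The condition on eigenvalues used in \eqref{U} is open, so $\U$ is holomorphic and invertible near $z^0$.

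By \eqref{UJ}, $\U^{-1}\qKZ_\si$ is a meromorphic family of homomorphisms $V_q^\si(z)\to\G(V(z))$. Its first nonzero Laurent coefficient $J_0$ is a homomorphism $V_q^\si(z^0)\to\G(V(z^0))$, independent of $\mu$, and
\[
\mathrm{Res}=\U(z^0,\mu)\,J_0 .
\]
The modules $\G(V(z^0))$ and $V(z^0)$ have the same submodules, and $\U$ preserves them. Hence $\mathrm{Res}\,M=J_0M$. This proves the claims about kernels and images, and shows that $J_0$ induces an isomorphism $M/M'\to\G(Z)$.

On $Z$, the operator $\U$ induces $e^{\tau(\mu)-\tau_Z(\mu)}$ times the solution \eqref{U} of the module $Z$. The roots of the Drinfeld polynomials of $Z$ lie in $\Xi$. So $Z$ is itself a tensor product of the kind fixed in Section \ref{yangian section}, with nonresonant parameters. Theorem \ref{leading} for $Z$ gives the last formula.
\end{proof}

\begin{remark}
In \cite{MV} the quantum coproduct is taken opposite to that of the Yangian. This corresponds to the order-reversing permutation $\si$, for which $\mathcal D_\si$ consists of the hyperplanes $z_j-z_k\in S_{jk}+\Z_{\ge0}$, $j<k$. Theorems \ref{singularities} and \ref{functorial} then give the pattern of poles, kernels and residues found there for $sl(2)$ Verma modules. We have not treated infinite-dimensional modules. For $\hbar\in\Q$ the integrals are still solutions, but we make no claim about their completeness.
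\end{remark}

\begin{remark}
The coefficients of \eqref{dyn} are polynomial in $z$. So parallel transport in $\mu$ is entire in $z$ and invertible. It continues $\qKZ_\si$ along any path avoiding the hypersurfaces $e^{\al(\mu)}=1$. Theorems \ref{map}, \ref{singularities}, \ref{determinant} and \ref{functorial} hold for the continued maps and integrals.
\end{remark}

\begin{remark}
The untwisted equation, $\mu=0$, is obtained as a limit. On the line $\mu=-\varepsilon\rho^\vee$, equation \eqref{dyn} has a simple pole at $\varepsilon=0$ with residue $-\hbar Q$, where $Q=\sum_{\al>0}f_\al e_\al$. The operator $Q$ is diagonalizable with rational eigenvalues. Since $\hbar\notin\Q$, we can write
\[
\qKZ_\si=M(\varepsilon,z)\,\varepsilon^{-\hbar Q}\,\qKZ^0_\si(z),\qquad M(0,z)=1,
\]
where $M$ is invertible, holomorphic near $\varepsilon=0$, and entire in $z$. Compare the coefficients of $\varepsilon^{-\hbar c}$ in \eqref{qKZ} and sum over the eigenvalues $c$ of $Q$. This shows that $\qKZ_\si^0$ is a fundamental solution of the qKZ equation with $\mu=0$. Its singularities are again described by Theorem \ref{singularities}.
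\end{remark}

\end{document}
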